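# Roots are unique up to conjugacy in every complex braid group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be the braid group of a finite complex reflection group. We prove that two elements of $B$ with the same $m$-th power, $m\ne0$, are conjugate. This extends Garnier's theorem from rank two to all ranks, and proves the corresponding conjecture for spherical Artin groups. The proof uses an action of $B$ on a CAT(−1) space, which we obtain from a monotonicity property of the metrics of Couwenberg, Heckman and Looijenga. The same property shows that the universal branched cover of a reflection arrangement is CAT(0), as Allcock conjectured for Coxeter arrangements.

## 1. Introduction

Let $W\subset U(V)$ be a finite complex reflection group, $V^\circ$ the complement of its mirrors, and $B(W)=\pi_1(V^\circ/W)$ its braid group. For real $W$ these are the Artin groups of spherical type. A group has *unique roots up to conjugacy* if $\alpha^m=\beta^m$ with $m\neq0$ implies that $\alpha$ and $\beta$ are conjugate.

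**Previous results.** This property is conjectured for all spherical Artin groups [DDGKM, Conjecture X.3.10], and Garnier [Ga] suggests that it holds for all complex braid groups. It has been proved:

- in type $A_n$, by González-Meneses [GM];
- in type $B_n$, and affine types $\tilde A_n$ and $\tilde C_n$, by Lee and Lee [LL];
- for $G(de,e,n)$ with $d\ge2$, by Corran, Lee and Lee [CLL];
- for elements with a central power, when $W$ is irreducible and well generated, by Bessis [Be];
- for all $W$ of rank two, by Garnier [Ga], as a case of his theorem on circular groups.

**Theorem A.** *For every finite complex reflection group $W$, the group $B(W)$ has unique roots up to conjugacy.*

To my knowledge this is new for $D_n$, $E_6$, $E_7$, $E_8$, $F_4$, $H_3$, $H_4$, for $G(e,e,n)$ with $e,n\ge3$, and for $G_{24}$, $G_{27}$, $G_{29}$, $G_{31}$, $G_{33}$, $G_{34}$.

We follow the plan of [GM], which requires a substitute for the Nielsen–Thurston classification. For irreducible $W$, Couwenberg, Heckman and Looijenga [CHL] construct flat metrics on $V^\circ$ depending on $\kappa\in[0,\kappa_0)$, Euclidean at $\kappa=0$. They also construct complex hyperbolic metrics on $\mathbb P(V^\circ)$ for $\kappa$ slightly larger than $\kappa_0$. Let $Y_\kappa$ and $X_\kappa$ be the metric completions of the respective universal covers.

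**Theorem B.** *Let $W$ be irreducible.*

1. *$Y_\kappa$ is CAT(0) for $0\le\kappa<\kappa_0$.*
2. *If $\dim V\ge2$ and $\kappa>\kappa_0$ is close to $\kappa_0$, then $X_\kappa$ is CAT(−1) after rescaling.*

For real $W$ and $\kappa=0$, part (1) is Allcock's conjecture [Al, Conjecture 1.4]. Panov and Petrunin generalised that conjecture and proved special cases [PP1]. In [PP2] they record it as open even for symmetric groups, and prove one of its consequences.

The main new ingredient is Proposition 3.1. It implies that the link of $Y_\kappa$ shrinks as $\kappa$ increases. A short closed geodesic in the link would therefore persist until $\kappa$ is near $\kappa_0$, where hyperbolicity excludes it. The persistence argument is in the spirit of Bowditch's work on short loops [Bo]. Sections 2–5 prove Theorem B, and Sections 6–7 prove Theorem A. Only Section 7 argues case by case.

**Conventions.** Hermitian forms are linear in the first variable. A dot means $\partial/\partial\kappa$. A *flat* $L$ is an intersection of mirrors, and $L^\circ$ is the set of its points lying in no smaller flat. By Steinberg's theorem, all points of $L^\circ$ have the same stabiliser $W_L$, a reflection group on $L^\perp$. A point of a mirror is *generic* if it lies on no other mirror.

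## 2. The Dunkl metrics

In Sections 2–5, $W$ is irreducible. For each mirror $H$, let $\ell_H$ be a unit linear form defining it, and $\pi_H$ the orthogonal projection onto $H^\perp$. By Schur's lemma $\sum\pi_H=c\,\mathrm{Id}$, and $c>1$ if $\dim V\ge2$. Put
$$\Omega_vw=\sum_H\frac{\ell_H(v)}{\ell_H}\,\pi_Hw,\qquad \nabla=d-\kappa\Omega,\qquad \nu=1-\kappa c,\qquad \kappa_0=1/c .$$
The tensor $\Omega$ is symmetric. The Euler field $E$ satisfies $\Omega_E=c\,\mathrm{Id}$ and $\nabla E=\nu\,\mathrm{Id}$. For $\nu\ne0$ put $Z=E/\nu$, so that $\nabla Z=\mathrm{Id}$.

**Theorem** ([CHL, §§2–3]). *The connection $\nabla$ is flat. There is a family of nonzero parallel Hermitian forms $h=h_\kappa$ on $V^\circ$, real analytic in $\kappa\geq0$, with $h_0$ the given inner product. The form $h$ is positive definite for $\kappa<\kappa_0$. If $\dim V\ge2$, then at $\kappa_0$ it is positive semidefinite with kernel $\mathbb CE$.*

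Parallelism gives $h_{tx}(v,v)=|t|^{2\nu-2}h_x(v,v)$. For $\kappa<\kappa_0$, the metric $g=\operatorname{Re}h$ is a flat cone with squared radius $\varphi=h(Z,Z)$. In rank one, $h=|x|^{-2\kappa}|dx|^2$ up to a constant.

### 2.1. Local structure

Let $0\neq z\in L^\circ$. Write $V=L\oplus V_1\oplus\dots\oplus V_r$ according to the irreducible factors $W_i$ of $W_L$. An index $i$ marks objects attached to $W_i$. We have $c_i<c$, because some root outside $V_i$ is not orthogonal to $V_i$. Fix $\varepsilon>0$ so that $\kappa c_i<1$ for all such factors and all $\kappa\le\kappa_0+\varepsilon$.

Let $\Omega^z$ be the part of $\Omega$ coming from mirrors through $z$. Then $\nabla^z=d-\kappa\Omega^z$ is a product connection on $L\times\prod V_i$. The next decomposition is due to [CHL]. We include a proof to control its dependence on $\kappa$.

**Lemma 2.1.** *There is a local biholomorphism $\Psi:(V,z)\to(V,0)$, tangent to the identity and analytic in $\kappa$, which carries $\nabla$ to $\nabla^z$ and preserves each mirror through $z$.*

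*Proof.* Let $\mathcal E$ be the radial field centred at $z$. The endomorphism $R=\Omega^z_{\mathcal E}$ equals $c_i$ on $V_i$ and $0$ on $L$. So $k-\kappa R$ and $k-\kappa\operatorname{ad}R$ are invertible for all integers $k\geq1$.

Put $\Delta=dM-\kappa\Omega M+\kappa M\Omega^z$. The Frobenius power series method gives a holomorphic matrix $M$, analytic in $\kappa$, with $M(z)=1$ and $\Delta(\mathcal E)=0$. The form $\Delta$ is covariantly closed. Its expansion in homogeneous terms starts in some degree $k\ge1$, where $dx$ has degree one. By Cartan's formula its leading term is killed by $k-\kappa\operatorname{ad}R$. Hence $\Delta=0$, and $A=M(1-\kappa R)M^{-1}$ is parallel.

As a vector-valued one-form, $A$ is closed, because $\nabla$ is torsion free. The same argument, using $k-\kappa R$, gives a holomorphic field $e=\mathcal E+O(|x-z|^2)$ with $\nabla e=A$. Its flow preserves $\nabla$, since $A$ is parallel.

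Let $\Psi$ be the Poincaré linearisation of $e$. Then $\Psi_*\nabla$ is invariant under dilations, so it equals its scaling limit $\nabla^z$. Comparing poles gives the assertion on mirrors when $\kappa\ne0$. For $\kappa=0$, $\Psi$ is a translation. ∎

For $0<\kappa<\kappa_0$, a parallel Hermitian form is unique up to a scalar. Indeed, a parallel endomorphism extends across generic points of mirrors by the lemma, hence to all of $V$. It is homogeneous of degree zero, so it is constant. It commutes with all $\pi_H$, so it is scalar. By uniqueness and analyticity, every $h_\kappa$ is invariant under the unitary normaliser of $W$.

Use $\Psi=(x_0,x_1,\dots,x_r)$ as coordinates. The holonomy around a circle $e^{i\theta}x_i$ is the scalar $e^{2\pi i\kappa c_i}\ne1$ on $V_i$ and is trivial on the other factors. Therefore
$$h=h^L\oplus\bigoplus_i\lambda_ih^i,\qquad E=z+\nu\Big(x_0+\sum_iZ_i\Big).\tag{1}$$
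Here $h^L$ is a constant form on $L$, and $h^L$ and $\lambda_i$ are analytic in $\kappa$. The formulas extend to $\kappa=0$ by continuity. After decreasing $\varepsilon$, all $\lambda_i$ are positive.

Near $z$ we use the positive parallel *reference metric* $\hat h=|dx_0|^2\oplus\bigoplus h^i$. Induction on rank, using (1) and homogeneity, gives the following, locally uniformly in $\kappa$. The metric $\hat h$ dominates a multiple of the Euclidean metric. For $\kappa<\kappa_0$, the function $\varphi$ extends continuously to $V$ and is comparable to $|x|^{2\nu}$, and $\{\varphi=1\}$ has finite diameter.

### 2.2. The projective metrics

Suppose $\dim V\ge2$. The one-form $\omega=h(\cdot,E)/\nu$ and the function $f=\omega(E)$ are analytic across $\kappa_0$. We have $\partial f=\nu\omega$ and $\partial\bar\partial f=\nu h$. By (1),
$$f=\frac{h^L(z,z)}\nu+2\operatorname{Re}\frac{h^L(x_0,z)}\nu+\nu\Big(h^L(x_0,x_0)+\sum\lambda_i\varphi_i\Big).$$
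At $\kappa_0$ the function $f$ is a nonnegative constant. If it were zero, then $f/\nu$ at $\kappa_0$ would be a nonconstant continuous plurisubharmonic function on $\mathbb P(V)$, which is impossible. So $f>0$ on $V\setminus0$ for $\kappa$ near $\kappa_0$, and
$$G=\frac hf-\nu\frac{|\omega|^2}{f^2}$$
defines a metric on $\mathbb P(V^\circ)$. It equals $h/f$ on the *horizontal* space $\ker\omega$.

Let $L'\subset L$ be the kernel of $h^L(\cdot,z)/\nu$. The slice $x_0\in L'$ is a chart of $\mathbb P(V)$ at $[z]$. On it, $g_C=h/f(z)$ is a product of flat cones. If $q$ is its squared radius, then $f=f(z)(1+\nu q)$ and
$$G=\frac{g_C}{1+\nu q}-\nu\frac{|\partial q|^2}{(1+\nu q)^2}.\tag{2}$$

### 2.3. Completions

Let $Y_\kappa$, $\Sigma_\kappa$ and $X_\kappa$ be the completed universal covers of $(V^\circ,g)$, of its unit sphere $\{\varphi=1\}$, and of $(\mathbb P(V^\circ),G)$. The first two are defined for $\kappa<\kappa_0$, the third for $\kappa$ near $\kappa_0$. The space $Y_\kappa$ is the Euclidean cone over $\Sigma_\kappa$.

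Local fundamental groups of an affine arrangement complement inject into the global one, as one sees by forgetting the other hyperplanes. This applies to $V^\circ$ and to $\mathbb P(V^\circ)$. Thus a point of $Y_\kappa$ over $z$ has a neighbourhood isometric to a ball about the apex of $L\times\prod Y_\kappa(W_i)$. Likewise $X_\kappa$ is locally $L'\times\prod Y_\kappa(W_i)$ with the metric (2). Finitely many such models suffice for $\Sigma_\kappa$ and $X_\kappa$, by compactness. The models are contractible with connected dense regular part, so $X_\kappa$ is simply connected.

## 3. The key inequality

**Proposition 3.1.** *For $0\le\kappa<\kappa_0$ and every tangent vector $v$ of $V^\circ$,*
$$|h(\Omega_vv,Z)|\le\frac c\nu\,h(v,v).$$

*Proof.* In rank one equality holds, so let $\dim V\ge2$. By continuity we may assume that $\kappa>0$, that $v\in V^\circ$, and that the line $x+tv$ meets the mirrors at distinct points $t_H$. Restrict everything to this line and put $u(t)=h(v,v)$. For $w\in V$, (1) and homogeneity give
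$$C^{-1}|w|\le|w|_h\le C|t-t_H|^{-\kappa}|w|\ \text{ near }t_H,\qquad |w|_h\asymp|t|^{\nu-1}|w|\ \text{ near }\infty.\tag{3}$$

*Step 1. The fractional Laplacian $(-\Delta)^\nu u$ is nonnegative away from the $t_H$.* After a translation, this means
$$\mathrm{p.v.}\!\int_{\mathbb C}\frac{u(t)-u(0)}{|t|^{2+2\nu}}\,dA\le0.\tag{4}$$
We twist by $t^{-\nu}$, as in Katz's middle convolution. The flat connection $D=\nabla-\nu\,dt/t$ on $\mathbb C\setminus\{0,t_H\}$ preserves $h'=|t|^{-2\nu}h$. For a square-integrable $V$-valued one-form $\theta$, put
$$Q(\theta)=\frac i2\int h'(\theta\wedge\theta)=\|\theta^{1,0}\|^2-\|\theta^{0,1}\|^2 .$$

There is no nonzero square-integrable holomorphic form $w(t)\,dt$. Indeed, by (3), $w$ would extend to an entire function with $\int_{|t|>1}|w|^2|t|^{-2}dA<\infty$. Such forms make up the orthogonal complement of the forms $(D\tau)^{1,0}$, with $\tau$ smooth and compactly supported. The latter are therefore dense among square-integrable $(1,0)$-forms. If $\theta$ is closed, Stokes' theorem gives
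$$Q(\theta)=Q(\theta-D\tau)\le\|(\theta-D\tau)^{1,0}\|^2 .$$
Hence $Q(\theta)\le0$ for every closed square-integrable $\theta$.

In a $\nabla$-parallel orthonormal frame near $0$, write $v=\sum v_kt^k$. Then $\sigma=\sum v_kt^k/(k-\nu)$ satisfies $D\sigma=v\,dt/t$. Let $\chi$ be a cutoff equal to $1$ near $0$. The form $\theta=v\,dt/t-D(\chi\sigma)$ is closed and vanishes near $0$. It is square-integrable by (3). Stokes' theorem on $|t|>\delta$ gives, for small $\delta$,
$$Q(\theta)=\int_{|t|>\delta}\frac{u\,dA}{|t|^{2+2\nu}}+\pi\sum_{k\ge0}\frac{|v_k|^2\delta^{2k-2\nu}}{k-\nu}.$$
The term $k=0$ equals $-u(0)\int_{|t|>\delta}|t|^{-2-2\nu}dA$, and the rest of the sum tends to zero with $\delta$. This proves (4).

*Step 2. The function $u$ is a Riesz potential.* Cutting off a test function at distance $\delta$ from $t_H$ changes its fractional Laplacian by $O\big(\delta^2(\delta+|t-t_H|)^{-2-2\nu}\big)$. By (3), this changes the pairing with $u$ by $O(\delta^{2-2\nu-2\kappa})$. The exponent is $2\kappa(c-1)>0$. So $(-\Delta)^\nu u\ge0$ as a distribution on all of $\mathbb C$.

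By the Riesz decomposition theorem [La, Chapter I], a nonnegative function with this property is the Riesz potential of a positive measure plus a nonnegative constant. Since $u=O(|t|^{2\nu-2})$, the constant vanishes and, by Fatou's lemma, the measure is finite:
$$u(t)=\int|t-a|^{2\nu-2}\,d\mu(a),\qquad\mu\ge0 .$$
The measure $\mu$ has a smooth density near $0$.

*Step 3.* Put $k(t)=|t|^{2\nu}/t$ and $F(t)=\nu^{-1}\int\big(k(t-a)-k(-a)\big)\,d\mu(a)$. As distributions,
$$F_{\bar t}=u,\qquad F_t=\frac{\nu-1}\nu\int\frac{|t-a|^{2\nu}}{(t-a)^2}\,d\mu(a).$$
By (3), the function $\varphi_t=h(v,Z)$ is $O(|t-t_H|^{-\kappa})$ at $t_H$ and $O(|t|^{2\nu-1})$ at infinity. It therefore satisfies $\varphi_{t\bar t}=u$ as a distribution on $\mathbb C$. So $\varphi_t-F$ is entire. Its mean modulus on the disc of radius $R$ is $o(R)$, so it is constant. Consequently
$$|\varphi_{tt}|=|F_t|\le\frac{1-\nu}\nu\,u .$$
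Finally, $\varphi_{tt}=h(\nabla_vv,Z)=-\kappa\,h(\Omega_vv,Z)$ and $1-\nu=\kappa c$. ∎

## 4. A contracting flow

Assume $\dim V\ge2$.

**Proposition 4.1.**

1. *For $0\le\kappa\le\kappa'<\kappa_0$ there is a homeomorphism $\Sigma_\kappa\to\Sigma_{\kappa'}$ that multiplies distances by factors in $[\nu'/\nu,\,1]$, where $\nu'=1-\kappa'c$.*
2. *For $\kappa,\kappa'$ near $\kappa_0$ there is an $e^{C|\kappa-\kappa'|}$-bi-Lipschitz homeomorphism $X_\kappa\to X_{\kappa'}$.*

For $\nu\ne0$ write $\dot h=h(S\cdot,\cdot)$. Differentiating $\nabla h=0$ gives $\nabla_vS=-\Omega_v-\Omega_v^*$, where the adjoint is taken for $h$. Regard $\kappa$ as time and consider the vector field
$$\xi=-\tfrac12SZ-\tfrac c\nu Z,\qquad\text{for which}\qquad\nabla_v\xi=-\tfrac12Sv-\tfrac c{2\nu}v+\tfrac12\Omega_v^*Z .$$
Using also $\dot Z=(c/\nu)Z$, we obtain
$$(\dot g+\mathcal L_\xi g)(v,v)=\operatorname{Re}h(\Omega_vv,Z)-\tfrac c\nu h(v,v),\qquad(\partial_\kappa+\xi)\,h(Z,Z)=0.\tag{5}$$
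By Proposition 3.1 the flow contracts when $\kappa<\kappa_0$. We must show that it does not run into the mirrors. In the next two lemmas we work near a point $z\ne0$, norms refer to $\hat h$, and $\Lambda=\sum_{H\ni z}\big|\log|\ell_H|\big|$. The parameter ranges over a compact set $J\subset(0,\kappa_0+\varepsilon]$.

**Lemma 4.2.** *We have $|h(\Omega_vw,Z)|\le C|v||w|$. If $\kappa_0\notin J$, then $|\xi|+\|\nabla\xi\|\le C(1+\Lambda)$.*

*Proof.* We use the following maximum principle. Let a continuous plurisubharmonic function, defined off the mirrors near $z$, be bounded above near each generic point of a mirror. Then on a smaller neighbourhood of $z$ it is bounded by its maximum on a fixed compact subset of $V^\circ$. To see this, restrict it to generic translates of a small disc through $z$ with direction in $V^\circ$.

By Lemma 2.1, the tensor $\Theta=\Omega-\Psi^*\Omega^z=-\kappa^{-1}(d\Psi)^{-1}d^2\Psi$ is holomorphic. Along each mirror it sends pairs of tangent vectors to tangent vectors. Near a generic point of $H$, the metric $\hat h$ is comparable to $|dx|^2+|\ell_H|^{-2\kappa}|d\ell_H|^2$, so $\|\Theta\|$ is bounded there. Since $\hat h$ is parallel, $\|\Theta\|$ is plurisubharmonic. It is therefore bounded near $z$, uniformly on $J$. The form $\omega=h(\cdot,Z)$ is bounded by (1). Now
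$$h(\Omega_vw,Z)=\sum_i\lambda_ih^i(\Omega^i_vw,Z_i)+\omega(\Theta_vw),$$
and the first assertion follows from Proposition 3.1 for the $W_i$, by polarisation.

In a parallel frame $S$ is pluriharmonic, so $\|S\|+\sum_{H\ni z}\log|\ell_H|^2$ is plurisubharmonic. Work in the product coordinates at a generic point of $H$, and let $P$ be the parallel orthogonal projection onto the normal factor. By the bound on $\Theta$ at that point, $S+\log|\ell_H|^2P$ has bounded covariant derivative, and so is bounded. The maximum principle gives $\|S\|\le C(1+\Lambda)$. The formulas for $\xi$ and $\nabla\xi$ finish the proof. ∎

**Lemma 4.3.** *For every small neighbourhood $U$ of $z$ there are a neighbourhood $U'$ and a constant $C$ with the following property. If $M\ge1$ and a vector field $\delta$ on $U\cap V^\circ$ satisfies $|\delta|+\|\nabla\delta\|\le M+\Lambda$, then on $U'\cap V^\circ$ we have $|\ell_H(\delta)|\le C(M+\Lambda)|\ell_H|$ for all $H$.*

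*Proof.* Mirrors not through $z$ cause no difficulty. We use induction on $\operatorname{codim}L$, for all $W$ at once. Since $\ell_H\circ\Psi$ is a unit times $\ell_H$, we may work in the product model.

Let $H$ belong to $W_i$. Let $\delta_i$ be the $V_i$-component of $\delta$, with the other coordinates frozen. The circle $e^{i\theta}x_i$ has length $O(\sqrt{\varphi_i})$, its holonomy on $V_i$ is a scalar different from $1$, and $\Lambda$ is constant on it. As $\delta_i$ is single-valued,
$$|\delta_i|\le C\sqrt{\varphi_i}\,(M+\Lambda).$$

Given a point $x$, dilate $V_i$ by $1/|x_i|$. On the shell $\frac12<|\cdot|<2$, the dilated field and its covariant derivative are bounded by $C(M+\Lambda(x)+\Lambda_i)$, where $\Lambda_i$ is the part of $\Lambda$ belonging to $W_i$. Points of the unit sphere of $V_i$ lie on flats of smaller codimension. Apply the induction hypothesis at finitely many of them. Since $d\ell_H/\ell_H$ is invariant under dilation, this gives the bound at $x$. ∎

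*Proof of Proposition 4.1.* Consider a compact time interval avoiding $0$ and $\kappa_0$. By (5), a trajectory of $\xi$ stays in a compact subset of $V\setminus0$. By the two lemmas, the sum $\Lambda$, now taken over all mirrors, satisfies $|d\Lambda/d\kappa|\le C(1+\Lambda)$ along it. So the flow exists throughout the interval and consists of diffeomorphisms of $V^\circ$.

For $\kappa<\kappa_0$ the flow preserves unit spheres. By Proposition 3.1, the first expression in (5) lies between $-(2c/\nu)g(v,v)$ and $0$. Integrating and lifting proves (1) for $\kappa>0$.

For horizontal $v$ we have $h(v,\xi)=-\frac12\dot\omega(v)$. So $\xi$ descends to a field $\bar\xi$ on $\mathbb P(V^\circ)$ that is smooth across $\kappa_0$. The metric $fG$ is the quotient by $U(1)$ of the metric on a level set of $h(Z,Z)=f/\nu$, and $df/d\kappa=-(c/\nu)f$ along trajectories. Hence (5) gives
$$(\dot G+\mathcal L_{\bar\xi}G)(v,v)=f^{-1}\operatorname{Re}h(\Omega_vv,Z)\qquad(v\text{ horizontal}).$$
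By Lemma 4.2 and (2), this is at most $C\,G(v,v)$ in modulus, uniformly near $\kappa_0$. This proves (2) on each side of $\kappa_0$.

In particular, along a trajectory the distance to the mirrors changes by a bounded factor as $\kappa\to\kappa_0$. By (2) the trajectory stays in a compact subset of $\mathbb P(V^\circ)$, so it continues across $\kappa_0$. The same argument on unit spheres continues the flow to $\kappa=0$. ∎

## 5. Proof of Theorem B

**Lemma 5.1.** *Suppose that $\nu<0$ and that the cone $Y=L'\times\prod Y_\kappa(W_i)$ is CAT(0). Then a small ball about its apex, with the metric (2), is CAT($\nu$).*

*Proof.* Rescale so that $\nu=-1$. In flat charts, (2) is then the ball model of complex hyperbolic space. Let $R_\theta$ be the isometric flow on $Y$ given by multiplication by $e^{i\theta}$ in those charts.

Put $x\cdot y=\frac12(|x|^2+|y|^2-d_Y(x,y)^2)$. Two points span a flat sector, possibly degenerate, in which $sx+ty$ is defined for $s,t\ge0$. The CAT(0) inequality gives $(sx+ty)\cdot w\ge s\,x\cdot w+t\,y\cdot w$. Hence
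$$b(p,q)=\operatorname{Re}(p_0\bar q_0)-p'\cdot q',\qquad p=(p_0,p'),\ q=(q_0,q')\in\mathbb C\times Y,$$
is sublinear in each variable. Let $R_\theta$ act on both factors. For $x,y$ near the apex put
$$\hat x=\frac{(1,x)}{\sqrt{1-|x|^2}},\qquad\cosh D(x,y)=\max_{|\theta|\le1}b(\hat x,R_\theta\hat y).$$
The maximum is attained at a small $\theta$, and $D(x,y)=0$ exactly when $x=y$. We show that $D$ is the distance $d_G$ of (2).

Fix $y$ and put $F=\cosh D(\cdot,y)$. Let $x$ be a regular point, and let $q=R_\theta\hat y$ realise the maximum there. The function $p'\mapsto p'\cdot q'$ is concave, homogeneous and $|q'|$-Lipschitz. In a flat chart it therefore has a supporting linear function $\operatorname{Re}\langle\cdot,w\rangle$ at $x$, with $|w|\le|q'|$.

Let $[\cdot,\cdot]$ be the standard Lorentzian Hermitian form and $\tilde q=(q_0,w)$, so that $[\tilde q,\tilde q]\ge1$. Then $F(x_1)\ge|[\hat x_1,\tilde q]|$ for $x_1$ near $x$, with equality at $x$. The right side is $[\tilde q,\tilde q]^{1/2}$ times the hyperbolic cosine of a complex hyperbolic distance. So $|dF|_G^2\le F^2-1$ wherever the Lipschitz function $F$ is differentiable. This gives $D\le d_G$.

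Conversely, let $l=D(x,y)>0$ and $p=\hat x$, with $q$ as above. Put
$$\gamma(t)=\frac{\sinh(l-t)\,p+\sinh(t)\,q}{\sinh l}=R_{\theta(t)}\widehat{x(t)},\qquad 0\le t\le l .$$
Sublinearity gives $b(\gamma(s),R_\theta\gamma(t))\le\cosh(s-t)$ for small $\theta$, with equality at $\theta=0$. By the local cone structure, a geodesic of $Y$ consists of finitely many straight segments, each in one stratum. On a stratum, $b$ is locally $\operatorname{Re}[\cdot,\cdot]$, and maximality at $\theta=0$ says that $\gamma$ is horizontal. So $x(t)$ has unit speed for $G$, and $d_G=D$.

Finally, sublinearity gives, for every $w$,
$$\cosh D(w,x(t))\le\frac{\sinh(l-t)\cosh D(w,x)+\sinh(t)\cosh D(w,y)}{\sinh l}.$$
This implies that geodesics are unique, and it is the CAT(−1) inequality. ∎

Let $\rho<\pi/2$. Say that a metric space has *property $Q(\rho,\theta)$* if, for all $s<\rho$, any four points whose cyclically consecutive distances are at most $s$ have a diagonal of length at most $2\theta s$. Put
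$$\theta_\rho=\sup_{0<s\le\rho}\frac{\arccos\sqrt{\cos s}}s<1 .$$

**Lemma 5.2.** *Let $\Sigma$ be a complete length space in which all balls of some fixed radius are CAT(1). Suppose that $\Sigma$ has $Q(\rho,\theta)$ for some $\theta<1$. Then points at distance less than $2\rho$ are joined by geodesics, triangles of perimeter less than $4\rho$ satisfy the CAT(1) inequality, and $\Sigma$ has $Q(\rho,\theta_\rho)$.*

*Proof.* Let $m,m'$ both lie within $s<\pi/2$ of $x$ and of $y$. Suppose the triangles $xmm'$ and $ymm'$ satisfy the CAT(1) inequality. The spherical formula for the medians to $mm'$ then gives
$$\cos\frac{d(x,y)}2\,\cos\frac{d(m,m')}2\ge\cos s.\tag{6}$$

Let $P(r)$ say that points at distance less than $r$ are joined by geodesics, and that triangles of perimeter less than $2r$ satisfy the CAT(1) inequality. It holds for small $r$. Assume $P(r)$ and put $r'=\min\big(2\rho,\,2r/(1+\theta)\big)$.

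Let $0<d(x,y)<r'$, and let $s$ be slightly larger than $d(x,y)/2$. For $m,m'$ as above, $Q(\rho,\theta)$ forces $d(m,m')\le2\theta s$. So both triangles have perimeter less than $2r$, and (6) holds. Thus the set of such approximate midpoints has diameter tending to zero as $s\downarrow d(x,y)/2$.

By completeness, midpoints exist, are unique and vary continuously. The same then holds for geodesics of length less than $r'$. Alexandrov's patchwork [BH, II.4.9] gives $P(r')$. After finitely many steps we reach $P(2\rho)$, and then (6) gives $Q(\rho,\theta_\rho)$. ∎

*Proof of Theorem B.* We use induction on rank, together with the fact that a Euclidean cone is CAT(0) exactly when its link is CAT(1) [BH, II.3.14]. In rank one, $\Sigma_\kappa=\mathbb R$.

In higher rank, all local factors $Y_\kappa(W_i)$ are CAT(0) by induction. Lemma 5.1 and the Cartan–Hadamard theorem [BH, II.4.1] prove (2). Also, for each $\kappa<\kappa_0$, all balls of some fixed radius in $\Sigma_\kappa$ are CAT(1).

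*The four-point property near $\kappa_0$.* Fix $\kappa_1>\kappa_0$ so close to $\kappa_0$ that $X_\kappa$ is $1.05$-bi-Lipschitz to $X_{\kappa_1}$ for all $\kappa<\kappa_0$ close to $\kappa_0$. The regular part of $\Sigma_\kappa$ is an $\mathbb R$-bundle over that of $X_\kappa$. Its metric is $\nu G+\vartheta^2$, where $\vartheta=\operatorname{Im}\omega$ is a connection form. The integral of $\vartheta$ over a closed loop depends only on the projected loop.

In the charts (2), the connection form is $\nu\operatorname{Im}\partial q/(1+\nu q)$, whose $G$-norm is $O(\nu)$. The space $X_{\kappa_1}$ satisfies a linear isoperimetric inequality [BH, III.H.2]. So a loop of $G$-length $l$ either lies in one chart, or is a sum of $O(l)$ loops of bounded length lying in charts. These loops can be taken in the regular part. Hence, with $C$ independent of $\kappa$,
$$\Big|\oint\vartheta\Big|\le C\nu l=C\sqrt\nu\cdot(\text{length for }\nu G).\tag{7}$$

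Take four regular points of $\Sigma_\kappa$, joined cyclically by regular paths of length at most $s$. Let $l_j$ be the $\nu G$-lengths of the projected paths, and $t_j$ the integrals of $\vartheta$. Then $l_j^2+t_j^2\le s^2$, and $\sum t_j=O(\sqrt\nu\,s)$ by (7).

In a CAT(0) space, the squares of the diagonals of a quadrilateral sum to at most the sum of the squares of its sides. Applying this in $X_{\kappa_1}$, the diagonals $D_1,D_2$ in $(X_\kappa,\nu G)$ satisfy $D_1^2+D_2^2\le(1.05)^4\sum l_j^2$. Lift almost minimising paths for these diagonals, use (7), and apply the same inequality in $\mathbb R$. The diagonals $d_1,d_2$ in $\Sigma_\kappa$ then satisfy
$$d_1^2+d_2^2\le D_1^2+D_2^2+(t_1+t_2)^2+(t_2+t_3)^2+O(\sqrt\nu\,s^2)\le6s^2$$
for small $\nu$. By density, $\Sigma_\kappa$ has $Q(\rho,\sqrt3/2)$ for every $\rho$, whenever $\kappa$ is close enough to $\kappa_0$.

*Propagation.* Fix $\rho<\pi/2$. Suppose $\Sigma_{\kappa'}$ has $Q(\rho,\theta_\rho)$ and $\kappa<\kappa'$. By Proposition 4.1(1), $\Sigma_\kappa$ has $Q(\rho,\theta_\rho\nu/\nu')$. The threshold $\rho$ is unchanged because the map $\Sigma_\kappa\to\Sigma_{\kappa'}$ does not increase distances. If $\nu/\nu'<1/\theta_\rho$, Lemma 5.2 restores $Q(\rho,\theta_\rho)$.

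Each step can multiply $\nu$ by a fixed factor greater than one, so finitely many steps reach any $\kappa\in[0,\kappa_0)$. Since $\rho<\pi/2$ was arbitrary, $\Sigma_\kappa$ is CAT(1). ∎

## 6. Roots

Now $W$ may be reducible. We may assume that $V^W=0$. Let $N=N(W)$ be its normaliser in $U(V)$. Let $\Gamma=\Gamma(W)$ be the group of all lifts of elements of $N$ to the universal cover of $V^\circ$. The image in $N$ of an element of $\Gamma$ is its *linear part*. The group $B=B(W)$ is the preimage of $W$. Scalar multiplication lifts to a central subgroup $\mathbb R\subset\Gamma$ of *rotations*. In rank one, $\Gamma=\mathbb R$.

For the induction we prove a stronger statement.

**Theorem A′.** *If $\alpha,\beta\in\Gamma$ satisfy $\alpha^{-1}\beta\in B$ and $\alpha^m=\beta^m$ with $m\geq1$, then they are conjugate by an element of $B$.*

Let $Y=Y(W)$ be the completed universal cover of $V^\circ$ for the Euclidean metric. For a flat $L$, forgetting the mirrors that do not contain $L$ gives a homomorphism $\gamma\mapsto\gamma'$ to $\Gamma(W_L)$. It is defined on the elements whose linear part preserves $L$. If $y\in Y$ lies over $L^\circ$, it maps the stabiliser $B_y$ isomorphically onto $B(W_L)$. Near $y$, the space $Y$ is equivariantly $L\times Y(W_L)$.

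Suppose $W$ is irreducible of rank at least two, and let $X$ be the CAT(−1) space of Theorem B. The group $\Gamma$ acts on it by isometries. By §2.3, $Y\setminus0\to X$ is a principal bundle for the universal cover of $\mathbb C^*$. We need two observations.

- **Every $\gamma\in\Gamma$ has a fixed point or a unique axis in $X$.** The group $N$ acts on $\mathbb P(V)$ through a finite group. So if $\gamma$ moves some point by less than a fixed constant, it preserves a model ball and fixes its apex. Otherwise $\gamma$ has positive translation length, and in a complete CAT(−1) space it then has a unique axis.
- **If $\gamma$ fixes a point of $X$, it acts on the fibre by a rotation.** The angle depends continuously on the point and is an argument of an eigenvalue of the linear part. It is therefore constant on the convex set $\operatorname{Fix}_X(\gamma)$. We call it the *rotation number* of $\gamma$.

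**Lemma 6.1.** *For every subgroup $K\le B$ there is $y\in\operatorname{Fix}_Y(K)$ such that $B_y$ is the pointwise stabiliser in $B$ of every nonempty open subset of $\operatorname{Fix}_Y(K)$.*

*Proof.* We use induction on rank. The statement passes to products. It is clear in rank one, and when $\operatorname{Fix}_Y(K)=\{0\}$. In the remaining irreducible case, all elements of $K$ have rotation number zero. So $\operatorname{Fix}_Y(K)\setminus0$ is the preimage of the convex set $\operatorname{Fix}_X(K)$. It is connected, and dense in $\operatorname{Fix}_Y(K)$. The statement holds near each of its points, by induction in the local model. By connectedness the resulting stabiliser is the same everywhere. ∎

**Lemma 6.2.** *Let $W$ be irreducible of rank at least two, and let $\alpha,\beta\in\Gamma$ satisfy $\alpha^m=\beta^m$. Then one of the following holds.*

- **(H)** *$\alpha$ and $\beta$ have a common axis in $X$, and $\alpha^{-1}\beta$ fixes every point of $Y$ over it. In particular, the linear part of $\alpha^{-1}\beta$ fixes a subspace of dimension at least two.*
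- **(E)** *After multiplying $\alpha$ and $\beta$ by the same rotation, they fix nonzero points $y_\alpha,y_\beta\in Y$ lying over the same $L^\circ$, and some positive power of $\alpha^m$ lies in $B_{y_\alpha}$.*

*Proof.* Suppose $\alpha^m$ has an axis. Then $\alpha$ and $\beta$ translate it by the same amount, so $u=\alpha^{-1}\beta$ fixes it pointwise. The element $1=\alpha^{-m}\beta^m$ is a product of $m$ conjugates of $u$ by powers of $\alpha$. So $u$ has rotation number zero. The fibres of $X\to\mathbb P(V)$ are discrete, so the image of the axis is not a point. This is (H).

Otherwise $\alpha$ and $\beta$ have bounded orbits in $X$, hence fixed points [BH, II.2.8]. Their rotation numbers agree, and we normalise them to zero. Their linear parts then have finite order. Replacing $m$ by a multiple, assume that $\alpha^m$ has trivial linear part.

Choose a point $y\in Y$ fixed by $\alpha$, lying over $L^\circ$ with $\dim L$ maximal. Then $y\ne0$. We claim that $\alpha'^m$ fixes only the apex of $Y(W_L)$.

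Suppose it fixes a nonzero point in some factor $Y(W_i)$. Let $\alpha'^k$ be the first power of $\alpha'$ preserving this factor. Its action on the factor has a power fixing a nonzero point. So it fixes a nonzero point $p$ itself: it has rotation number zero, or is trivial if $W_i$ has rank one. Then $\alpha'$ fixes $(p,\alpha'p,\dots,\alpha'^{k-1}p,0,\dots,0)$. Taking $p$ small contradicts the choice of $y$. This proves the claim.

Thus $\operatorname{Fix}_Y(\alpha^m)$ coincides with $L\times\{0\}$ near $y$. By Lemma 6.1, $B_y$ is its pointwise stabiliser. So $B_y$, and with it $W_L$ and $L$, depend only on $\alpha^m=\beta^m$. This is (E). ∎

The group $N(W_L)$ acts, through lifts, on the conjugacy classes of $B(W_L)$. Say that an element of it *respects* $x\in B(W_L)$ if it preserves the class of some positive power of $x$. The next proposition is proved in Section 7, assuming Theorem A′ in smaller rank.

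**Proposition 6.3.** *Let $W$ be irreducible and $L\ne0$ a flat. Let $a,b\in N$ lie in the same coset of $W$, and suppose each fixes a vector of $L^\circ$. Suppose their restrictions to $L^\perp$ have lifts $\alpha',\beta'\in\Gamma(W_L)$ with $\alpha'^m=\beta'^m=x\in B(W_L)$. Then there is $w\in W$ that preserves $L$, respects $x$, and satisfies $wbw^{-1}=a$ on $L$.*

*Proof of Theorem A′.* We use induction on rank, the case of rank at most one being clear.

Suppose $W$ is reducible. Then $\alpha$ and $\beta$ permute its factors in the same way, and we treat each cycle separately. For a cycle of length $k$, induction gives $g_1$ conjugating $\alpha^k$ to $\beta^k$ on the first factor. Define $g_{i+1}=\beta g_i\alpha^{-1}$ on the successive factors. Then $(g_1,\dots,g_k)$ conjugates $\alpha$ to $\beta$.

Now let $W$ be irreducible. Induction and the isomorphism $B_y\cong B(W_L)$ give the following.

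$(*)$ If $y\ne0$, $\alpha$ normalises $B_y$, $\beta\in\alpha B_y$, and $\alpha'^k=\beta'^k$ for some $k\ge1$, then $\alpha$ and $\beta$ are conjugate under $B_y$.

In case (H), let $K$ be the pointwise stabiliser in $B$ of the preimage of the axis. It is normalised by $\alpha$ and contains $\alpha^{-1}\beta$. By Lemma 6.1, $K=B_y$ for some $y$, and $y\neq0$ since $K\ne B$. So $(*)$ applies.

In case (E), let $a,b$ be the linear parts, and take $w$ from Proposition 6.3. The set $\operatorname{Fix}(b)\cap L^\circ$ is a complex vector space minus finitely many hyperplanes, so it is connected. By lifting a path in it, we move $y_\beta$ through fixed points of $\beta$ until some lift $g\in B$ of $w$ sends it to $y_\alpha$. Then $\beta_1=g\beta g^{-1}$ lies in $\alpha B_{y_\alpha}$. Since $w$ respects $x$, the elements $\beta_1'^k$ and $\alpha'^k$ are conjugate in $B(W_L)$ for some $k\geq1$. After conjugating $\beta_1$ by an element of $B_{y_\alpha}$, we can apply $(*)$. ∎

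## 7. Proof of Proposition 6.3

We use the following standard facts.

- **(S)** Two elements of a coset $Wa$, with $a$ of finite order normalising $W$, that fix regular vectors are conjugate under $W$ [Sp, §6].
- **(LS)** The maximal fixed spaces $F$ of elements of $Wa$ form one $W$-orbit. The stabiliser of $F$ induces on it a reflection group $\overline W$. Its mirrors are the traces of the mirrors of $W$ not containing $F$. Its degrees are those of the basic invariants fixed by $a$, the invariants being chosen as eigenvectors. See [LS] and [LT, Chapters 11–12], also for the identification of $\overline W$.
- **(N)** For irreducible $W$, the group $N/U(1)W$ is cyclic, except that it is $\mathfrak S_3$ for $G(4,2,2)$ and $D_4$, and $\mathfrak A_4$ for $G(3,3,3)$. In rank at least three, apart from these exceptions, $N=U(1)G(r,1,n)$ for $W=G(r,e,n)$. For exceptional $W$ of rank at least three, $N=U(1)W$, except for $F_4$, where the index is two [BMM2, §3].

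For $G(3,3,3)$ we have more precisely $N=U(1)G_{26}$. The quotient $G_{26}/W\cong G_4$ acts by its reflection representation on the two cubic invariants, and fixes a basic sextic invariant. We also use the lists of parabolic subgroups in [OT, Appendix C].

If $\dim L=1$, take $w=1$. If $L=V$, use (S). So assume $2\le\dim L<\dim V$. Note that $a$, $b$, and the scalars on each irreducible factor of $W_L$ all respect $x$.

### 7.1. Monomial cosets

Suppose $W=G(r,e,n)$, $a=\zeta^{-1}u$ and $b=\zeta^{-1}u_1$, with $u\in G(r,1,n)$ and $u_1\in Wu$. For $r=1$ we work in the permutation representation.

After a diagonal change of coordinates, $L$ is described by a zero block of coordinates, possibly empty, and by other blocks on which the coordinates take common values $t_j$. On $L^\circ$ the $t_j^r$ are distinct. Colour each of these other blocks by its size and by the conjugacy class of the corresponding component of $x$, which is an ordinary braid. On the coordinates $t_j$, both $u$ and $u_1$ act through $R=\prod_\gamma G(r,1,n_\gamma)$, where $n_\gamma$ is the number of blocks of colour $\gamma$. Let $d$ be the order of $\zeta^r$.

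Suppose first that all $t_j$ are nonzero for both fixed vectors. By (S), $u$ and $u_1$ are conjugate in $R$. All their cycles have length $d$. The centraliser of $u$ contains each cycle, whose entries have product $\zeta^d$. It also contains the scalars $\mu_r$ on each cycle, giving products $\mu_r^d$. Together these generate $\mu_r$. So we can choose the conjugating element to have product of entries $1$ in each colour. Lift it to a block matrix $w$ with scalar blocks, equal to the identity on the zero block. Then $w\in G(r,r,n)\subset W$, and $w$ respects $x$.

A coordinate $t_j$ can vanish only if $e=r$ and there is no zero block. At most one vanishes, and its block has size one unless $r=1$. In this situation the entries of $u$ and of $u_1$ have the same product.

- If $d>1$, a colour contains a vanishing block exactly when $d\nmid n_\gamma$. After a permutation within that colour, the same block vanishes for both vectors. Apply the previous argument to the other blocks. The remaining entries then agree, because the products agree.
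- If $d=1$, we may take $\zeta=1$. Then $u$ and $u_1$ act trivially on the $t_j$, except possibly for one entry equal to the common product. A transposition of blocks of size one suffices.

By (N), up to conjugation in $N$ there remain the exceptional groups, the triality cosets of $D_4$, and the cosets of $G(3,3,3)$ with image of order two in $\mathfrak A_4$. We may assume $a\notin W$, since otherwise $a=b=1$ on $L$.

### 7.2. Conjugating on $L$

We first find $g\in W$, preserving $L$, with $gbg^{-1}=a$ on $L$. Let $F$ be a maximal fixed space, fixed by $\tau\in Wa$. It suffices to prove:

$(\dagger)$ Distinct $\overline W$-orbits of flats in $F$ have non-conjugate pointwise stabilisers in $W$.

Indeed, by (LS) and $(\dagger)$, we can conjugate $a$ and $b$ so that their given fixed vectors lie in the same open flat of $F$. These vectors then lie in the same open flat of $V$, on which both elements agree with $\tau$.

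Statement $(\dagger)$ is trivial if $\dim F\le1$. This covers the remaining cosets of $G(3,3,3)$, which act on the invariants with eigenvalues $(i\lambda^3,-i\lambda^3,\lambda^6)$. It is also trivial if $\dim F=2$ and $\overline W$ has one class of mirrors. Outside type $E$, inspection of the degrees leaves the following cases.

- **Folded diagrams.** For twisted $F_4$ and $D_4$, the two classes of mirrors of $I_2(8)$ and $I_2(6)$ have stabilisers $2A_1,B_2$ and $A_1,3A_1$ respectively.
- **Other planes with two classes of mirrors.** If $(\dagger)$ failed, the number $k$ of mirrors of $\overline W$ would divide the number $k'$ of mirrors, in one $W$-orbit, that do not contain $F$. It does not:

| $W$ | $G_{25}$ | $F_4$ | $G_{31}$ | $G_{31}$ | $G_{32}$ | $G_{33}$ | $G_{34}$ |
|---|---|---|---|---|---|---|---|
| $\overline W$ | $G_5$ | $G_5$ | $G_9$ | $G_{10}$ | $G_{10}$ | $G_6$ | $G_{10}$ |
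| $k$ | 8 | 8 | 18 | 14 | 14 | 10 | 14 |
| $k'$ | 12 | 12 | 60 | 60 | 40 | $45-j$ | $126-j$ |

In the last two columns $F$ is not regular, and $j$ counts the mirrors of a nontrivial parabolic subgroup of corank at least two. So $j\in\{1,2,3,4,6,9\}$ for $G_{33}$, and $j\in\{1,\dots,7,9,10,12,18\}$ for $G_{34}$.

- **$W=G_{33}$ and $\overline W=G_{26}$.** Here $F$ is regular. The only positive solution of $45=9k_1+12k_2$ is $(1,3)$. So the five classes of proper nonzero flats of $G_{26}$ lie on $1,3,4,9,12$ mirrors of $W$, and these numbers are distinct.

In type $E$, write $Wa=\zeta^{-1}W$ with $\zeta$ of order $d$. For $E_7$ and $E_8$, an odd $d$ and $2d$ give the same cosets. The nontrivial stabilisers of nonzero points of $F$ are the Weyl groups of the proper $d$-split Levi subgroups [BMM1] other than tori. They are listed below, with one entry for each $\overline W$-orbit of flats.

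| $W$ | $d$ | $\overline W$ | stabilisers |
|---|---|---|---|
| $E_6$ | 2 | $F_4$ | $A_1$, $2A_1$, $A_2$, $3A_1$, $2A_2$, $A_3$, $D_4$, $A_5$, $A_2{+}2A_1$, $2A_2{+}A_1$ |
| | 3 | $G_{25}$ | $A_2$, $2A_2$, $D_4$ |
| | 4 | $G_8$ | $A_3$ |
| | 5 | cyclic | $A_1$ |
| | 6 | $G_5$ | $A_2$, $2A_2$ |
| $E_7$ | 3 | $G_{26}$ | $A_2$, $3A_1$, $A_2{+}3A_1$, $D_4$, $A_5$ |
| | 4 | $G_8$ | $3A_1$, $D_4{+}A_1$ |
| | 5 | cyclic | $A_2$ |
| | 8, 12 | cyclic | $3A_1$ |
| $E_8$ | 3 | $G_{32}$ | $A_2$, $2A_2$, $D_4$, $D_4{+}A_2$, $E_6$ |
| | 4 | $G_{31}$ | $2A_1$, $4A_1$, $2A_2$, $D_4$, $2A_2{+}2A_1$, $2A_3$, $D_6$ |
| | 5 | $G_{16}$ | $A_4$ |
| | 7 | cyclic | $A_1$ |
| | 8 | $G_9$ | $4A_1$, $D_4$ |
| | 9 | cyclic | $A_2$ |
| | 12 | $G_{10}$ | $2A_2$, $D_4$ |

The first row is diagram folding. The others can be checked by counting mirrors as above, since the degrees of a stabiliser in $\overline W$ are among those of the stabiliser in $W$. No row has a repeated entry, so $(\dagger)$ holds.

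### 7.3. Respecting $x$

Let $\bar a,\bar b$ be the images of $a,b$ in $\bar N=N(W_L)/W_L$. They are conjugate by the image of $g$.

Suppose $\bar a=\bar b$. Then $a^{-1}b$ agrees on $L$ with an element of the pointwise stabiliser of $L^\perp$ in $W$. This stabiliser is a reflection group on $L$, by Steinberg's theorem. It is normalised by $a$, acts freely on $L^\circ$, and respects $x$. So (S) provides $w$. It therefore suffices to prove:

$(\ddagger)$ Either $\bar a=\bar b$, or $g$ respects $x$.

On a factor of $W_L$ of type $A_k$ that occurs only once, both alternatives hold, since its normaliser is generated by the factor and the scalars. Discard such factors. By the lists of parabolic subgroups of corank at least two, and by the table above, what remains is trivial or is one of the following.

**(a) Two or three factors of rank one.** Here $x$ is a tuple of integers. If $a$ and $b$ fix each factor, then $\alpha'=\beta'$ on these factors, because roots are unique in $\mathbb R$. If they generate a transitive permutation group, the tuple is constant. Otherwise there are three factors, and $a,b$ induce the same transposition. Then $g$ centralises it, and so preserves the tuple.

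**(b) $4A_1$ in $E_8$.** The elements $a$ and $b$ induce double transpositions if $d=4$, and four-cycles if $d=8$. If these permutations differ, they generate a transitive group, and the tuple is constant. If they agree, then $\bar a=\bar b$, since $\zeta a$ and $\zeta b$ are real.

**(c) $2A_2$ or $2A_3$, in type $E$ or in $G_{34}$.** If $a$ exchanges the two factors, all of $\bar N$ respects $x$. This happens in $E_6$ for $d=2$, by folding. It also happens there for $d=6$, since otherwise the regular space $F$ would have dimension at least three.

In the other cases, suppose $a$ preserves both factors and acts on them by scalars $\lambda_1,\lambda_2$ modulo $W_L$. Write $Wa=\zeta^{-1}W$, and put $e=2$ in type $E$ and $e=6$ for $G_{34}$. The field of definition of $W$ gives $\lambda_j^e=\zeta^{-e}$.

The eigenvalues of $a$ on $V/W$ lie in $\langle\zeta^e\rangle$. Near the fixed vector, $V/W$ is isomorphic to $V/W_L$, so these eigenvalues include $\lambda_j^2$ and $\lambda_j^3$. Hence $\lambda_j\in\langle\zeta^e\rangle$. The $e$-th power map of this finite group is thus surjective, hence injective. So $\lambda_1=\lambda_2$, the element $\bar a$ is central, and $\bar a=\bar b$.

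**(d) $2A_2+2A_1$ in $E_8$, with $d=4$.** The argument in (c) shows that $a$ exchanges the two factors $A_2$. It exchanges the two factors $A_1$ because $(\zeta\tau)^2=-1$. So all of $\bar N$ respects $x$.

**(e) One irreducible factor.** By (N), $\bar N$ is abelian, and so $\bar a=\bar b$, unless the factor is $G(4,2,2)$, $G(3,3,3)$ or $D_4$. For these three groups we apply Lemma 6.2 to $\alpha'$ and $\beta'$. In case (E), call the resulting flat $L_1$.

*The factor $G(4,2,2)$.* In case (H) the linear parts agree. They also agree if $L_1$ is a line, by uniqueness of roots in the transverse rank-one group. Otherwise a power of $x$ is a rotation, and is respected by everything.

*The factor $G(3,3,3)$.* The element $\bar a^{-1}\bar b$ lies in $[\bar N,\bar N]=Q_8\subset G_4$. A nontrivial element of $Q_8$ fixes only a line in $\mathbb C^3/G(3,3,3)$. So (H) forces $\bar a=\bar b$.

In case (E), suppose the stabiliser of $L_1$ is trivial or of type $A_1$. Then a power of $x$ is a rotation times a power of a braided reflection. There is one class of mirrors, so all of $\bar N$ respects $x$. Otherwise the stabiliser has type $A_2$. The four classes of such flats are permuted transitively by $\mathfrak A_4$, so $\bar a$ and $\bar b$ lie over the same subgroup of order three. The preimage of this subgroup in $\bar N$ is abelian, and the subgroup is its own normaliser in $\mathfrak A_4$. As $\bar a$ and $\bar b$ are conjugate, they are equal.

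*The factor $D_4$.* Here $\bar N=(U(1)/\pm1)\times\mathfrak S_3$. Suppose $\bar a\ne\bar b$. If their images in $\mathfrak S_3$ are distinct transpositions, they generate $\mathfrak S_3$, and all of $\bar N$ respects $x$. Otherwise the images are the two trialities $\sigma^{\pm1}$, and it suffices to find a transposition respecting $x$. Let $s_0$ be the Artin generator at the branch node, and $s_1,s_2,s_3$ the others.

In case (H), the element $u=\alpha'^{-1}\beta'$ lies in $B(D_4)\sigma^{\pm1}$. Its linear part fixes a plane. By (LS) this plane is conjugate to the fixed plane of $\sigma$, so only finitely many of its lines lie in mirrors. Hence the axis contains a regular point, and $u^3=1$. By Theorem A′ for $D_4$, we may conjugate so that $u=\sigma^{\pm1}$. Now $x$ commutes with $u$. The fixed subgroup of $\sigma$ in $B(D_4)$ is $\langle s_0,\,s_1s_2s_3\rangle$ [Mi], and $\mathfrak S_3$ fixes it pointwise.

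In case (E), the class of $L_1$ is invariant under triality. So its stabiliser is trivial or of type $A_1$, $A_2$ or $3A_1$. In the first three cases, a power of $x$ is conjugate to a rotation times an element of $\langle s_0,s_1\rangle$, which a transposition fixes. In the last case $\alpha'$ permutes the three factors cyclically. So a power of $x$ is conjugate to a rotation times a power of $s_1s_2s_3$, which $\mathfrak S_3$ fixes.

This proves $(\ddagger)$, and with it Proposition 6.3, Theorem A′ and Theorem A. ∎
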